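\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}
\title{A sharp Weyl law for the magnetic Schr\"odinger operator,\\ uniform in the field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\scal}[2]{\langle#1,#2\rangle}
\newcommand{\ab}{\langle\alpha\beta\rangle}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
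\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}
\maketitle

\begin{abstract}
Let $H_{A,q}$ be a Schr\"odinger operator with magnetic field $B$ and potential $q\ge0$ on a compact Riemannian manifold $\Omega$ of dimension $n\ge2$, with Neumann or Dirichlet conditions if there is a boundary. We prove that, for every $k$,
$$
\Big|\lambda_k(H_{A,q})-\mathcal W_n\big(k/\abs\Omega\big)^{2/n}\Big|\le C\Big(k^{1/n}+\int_\Omega(\abs B+q)\Big),
$$
where $\mathcal W_n$ is the Weyl constant and $C$ depends only on the manifold. No derivative of $B$ and no higher integrability enters. The exponent $1/n$, the linear dependence on $B$ and the $L^1$ norm are all optimal. The result extends to Lipschitz domains and to unitary connections on arbitrary Hermitian bundles. The main step is a square function estimate for a damped resolvent, which takes the place of the wave parametrix.
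\end{abstract}

\section{Introduction}\label{intro}

Let $(M,g)$ be a closed connected Riemannian manifold of dimension $n\ge2$, or the Euclidean space $\R^n$, and let $\Omega\subset M$ be a nonempty bounded open set. We allow $\Omega=M$, and the interior of any compact manifold with boundary arises in this way. A real $1$-form $A$ defines the connection $\nabla^A=d-iA$ on complex functions, with {\it magnetic field} $B=dA$. More generally, $\nabla^A$ will be any smooth unitary connection on a Hermitian bundle of rank $r$ over a neighbourhood of $\overline\Omega$, and $B$ its curvature. For a continuous real function $q$ on $\overline\Omega$ we consider
$$
H_{A,q}=(\nabla^A)^\star\nabla^A+q
$$
with Dirichlet conditions or, if $\Omega$ is Lipschitz, with magnetic Neumann conditions. The case $\Omega=M$ counts as Lipschitz. We write $\lambda_1(H_{A,q})\le\lambda_2(H_{A,q})\le\dots$ for the eigenvalues and $\cN(\lambda)$ for the number of those not exceeding $\lambda$.

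\smallskip
The question studied here is how far a magnetic field can move these eigenvalues. Colbois, El Soufi, Ilias and Savo \cite{CEIS} obtained upper bounds compatible with the Weyl law. On a closed manifold they take the form
\begin{equation}\label{ceis}
\lambda_k(H_{A,q})\le c([g])\Big(\frac k{\abs M}\Big)^{2/n}+\frac1{\abs M}\Big(d_A^2+\frac{\norm B_{L^2}^2}{\lambda''_{1,1}(M)}+\int_Mq\Big),
\end{equation}
where $d_A$ is the distance from the harmonic part of $A$ to the integral lattice and $\lambda_{1,1}''$ is the first eigenvalue on co-exact $1$-forms. This bound is quadratic in the field, whereas Landau levels grow linearly, and it does not carry the Weyl constant. For the first eigenvalue of a closed surface, Erd\H os \cite{Er} proved a bound in terms of $\int\abs B$. For plane domains, mainly with constant field, see \cite{CLPS}.

\smallskip
For a fixed smooth operator, the Weyl law with sharp remainder is due to Avakumovi\'c \cite{Av}, H\"ormander \cite{Ho} and, with boundary, Seeley \cite{Se}. Fixed singular scalar potentials are treated in \cite{FS,HuS}. Fields that grow with the energy belong to the semiclassical theory of Helffer and Robert \cite{HR}. The closest result to ours is that of Sobolev \cite{So} (see also \cite{Mi}): for a potential $tA$ his remainder is linear in $t$, but its constant depends on the higher derivatives of $A$. Bronstein and Ivrii \cite{BI} obtain the sharp semiclassical remainder for coefficients whose first derivatives have a logarithmic modulus of continuity; see also \cite{Iv}.

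\smallskip
We show that the only information needed on the field is its total absolute flux $\int\abs B$. This holds for all eigenvalues, in all dimensions, from above and from below.

\subsection{Preliminary facts and notation}

The operator $H_{A,q}$ is defined by the form $\int_\Omega(\abs{\nabla^Au}^2+q\abs u^2)$ on $H^1_0$ (Dirichlet) or on $H^1$ (Neumann). We denote by $\abs B$ the largest operator norm of $B(Y,Y')$ over unit vectors $Y,Y'$, by $\omega_n$ the volume of the unit ball of $\R^n$, and we set
$$
\mathcal W_n=4\pi^2\omega_n^{-2/n},\qquad \partial_s\Omega=\{x\in M:d(x,\partial\Omega)<s\}.
$$
The operator, trace and Hilbert--Schmidt norms are $\norm\cdot$, $\norm\cdot_1$ and $\norm\cdot_2$. Unless stated otherwise, constants $C$ depend on $(M,g)$ and $r$, and also on $\Omega$ in the Neumann case. They never depend on the bundle, on $A$, on $q$ or on the energy. We use the following standard facts.

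\begin{prop}\label{facts}
\begin{enumerate}
\item For $0<s\le1$ the kernel of $e^{-sH_{A,0}}$ is bounded by $Cs^{-n/2}$.
\item If $\gamma(s,\cdot)$ is a smooth family of paths, the covariant derivative in $s$ of the parallel transport along $\gamma(s,\cdot)$ has norm at most $\int\norm{B(\partial_s\gamma,\partial_t\gamma)}\,dt$.
\item If $T$ is of trace class, with eigenvalues $y_j$, then $\sum y_j=\Tr T$ and $\sum\abs{y_j}^2\le\norm T_2^2$.
\end{enumerate}
\end{prop}

The first assertion combines domination by the scalar heat semigroup with the usual scalar bound \cite{HSU,Ou}. The second is obtained by differentiating the equation of parallel transport. The third consists of the theorems of Lidskii and Weyl \cite{Si}.

\subsection{Statement of results}

\begin{thm}\label{main}
Let $\Omega$ be Lipschitz. There is a constant $C=C(M,g,\Omega,r)$ such that, for every connection, every $q\ge0$, either boundary condition and every $k\ge1$,
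\begin{equation}\label{mainineq}
\Big|\lambda_k(H_{A,q})-\mathcal W_n\Big(\frac k{r\abs\Omega}\Big)^{2/n}\Big|\le C\Big(k^{1/n}+\int_\Omega(\abs B+q)\Big).
\end{equation}
\end{thm}

This is deduced from an estimate of the counting function. Put $\kappa=1$ if $M$ is closed and $\kappa=0$ if $M=\R^n$.

\begin{thm}\label{count}
For every connection, every $\lambda\ge1$ and every $q\ge-\lambda$,
\begin{multline}\label{countineq}
\Big|\cN(\lambda)-\frac{r\omega_n\abs\Omega}{(2\pi)^n}\lambda^{n/2}\Big|\\
\le C\Big(\kappa\abs\Omega\lambda^{\frac{n-1}2}+\abs{\partial_{1/\sqrt\lambda}\Omega}\,\lambda^{\frac n2}+\lambda^{\frac n2-1}\int_\Omega(\abs B+\abs q)\Big).
\end{multline}
In the Dirichlet case $\Omega$ is an arbitrary bounded open set and $C$ depends only on $(M,g)$ and $r$. In the Neumann case $\Omega$ is Lipschitz and $C$ depends also on $\Omega$.
\end{thm}

On a surface the last term does not depend on $\lambda$. Thus, up to the classical remainder, {\it each quantum of flux changes the number of eigenvalues below any given energy by a bounded amount}, however the flux is distributed. As a by-product, the boundary term in \eqref{countineq} is free of the logarithm in Courant's estimate \cite{Co}; for Riesz means of positive order without field, that logarithm was removed by Frank and Larson \cite{FL}.

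Section \ref{last} gives consequences for gaps, multiplicities and semiclassical asymptotics, and shows that \eqref{mainineq} is optimal. Our constants are not explicit and depend on the metric, not just on its conformal class. For weak fields and small $k$, the bound \eqref{ceis} and its refinements in \cite{CEIS} can therefore be better.

\smallskip
The proof has two parts. In Section \ref{reduction} we compare $H_{A,q}-\lambda$ with bounded operators that obey the symbolic calculus of the free particle, up to local errors whose total size is the right-hand side of \eqref{countineq}. This is a rough version of gauge invariant magnetic perturbation theory \cite{Ne}. In Section \ref{model} we count the negative eigenvalues of such operators. We add an absorbing potential which dominates the errors, bound the resolvent locally with a Morawetz multiplier (compare \cite{PV}), and compute its trace by a sum rule of the kind used by Harrell and Stubbe \cite{HaS}. Estimating the defect of the sum rule at each spectral scale separately would lose a logarithm. The central point, Lemma \ref{square}, is that these defects are summable over the scales.

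\section{Reduction to a model operator}\label{reduction}

\subsection{Rescaling}\label{rescaling}

Fix $\lambda$, and replace $g$ by $\lambda g$ and $q$ by $q/\lambda$. In Sections \ref{reduction} and \ref{model} everything refers to these rescaled data; in particular $q\ge-1$. Put
$$
h=\kappa\lambda^{-1/2},\qquad \mu=(\abs B+\abs q)\one_\Omega,\qquad c_\Omega=r(2\pi)^{-n}\abs\Omega,
$$
$$
m=h\abs\Omega+\abs{\partial_1\Omega}+\int\mu .
$$
Inequality \eqref{countineq} becomes
\begin{equation}\label{goal}
\abs{\cN(1)-c_\Omega\omega_n}\le Cm .
\end{equation}
Proposition \ref{facts}(1) gives $\cN(1)\le e^2\Tr e^{-H_{A,0}}\le C\abs\Omega$, so we may assume that $h$ is smaller than any fixed constant. Distance spheres of radius $s$ have area at most $Cs^{n-1}$.

Let $X=(X_1,\dots,X_\nu):M\to\R^\nu$ be the dilate by $\sqrt\lambda$ of a fixed isometric embedding. It is isometric, and its derivatives of order at least two are $O(h)$. For $M=\R^n$ we take Cartesian coordinates. With $D_j=\nabla^A_{\operatorname{grad}X_j}$ we have
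$$
\sum_j\abs{D_ju}^2=\abs{\nabla^Au}^2,\qquad D_j^\star=-D_j+O(h).
$$

Let $\pi$ be the nearest point projection onto $M$ and let $\rho>0$ be a small constant; we read $\rho/h=\infty$ when $h=0$. For points $x_1,x_2,x_3$ at mutual distances at most $D\le4\rho/h$, and $t$ in the standard simplex, put $\pi_t=\pi(\sum t_iX(x_i))$. This parametrizes a triangle, whose sides are the {\it segments} $[x_i,x_j]$. In normal coordinates, the differential of $\pi_t$ with respect to $x_i$ is $t_i(\mathrm{Id}+O(\rho))$. Hence, for $\rho$ small,
\begin{equation}\label{geom}
\begin{gathered}
\abs{\partial_t\pi_t}\le CD,\qquad d(\pi_t,x_i)\le2D,\\
x_i\mapsto\pi_t\ \text{multiplies distances by a factor in }[t_i/2,\,2t_i].
\end{gathered}
\end{equation}
Let $\cP(x,y)$ be the parallel transport from $y$ to $x$ along $[x,y]$. If the triangle lies in $\Omega$, Proposition \ref{facts}(2) gives
$$
\norm{\cP(x_1,x_3)\cP(x_3,x_2)-\cP(x_1,x_2)}\le CD^2\int\mu(\pi_t)\,dt .
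$$
Suppose that the $x_i$ are independent random points with densities bounded by $C$, and that the triangle always lies in a set $O\subset\Omega$. For each $t$ some $t_i$ is at least $1/3$. Changing variables from this $x_i$ to $\pi_t$, we obtain
\begin{equation}\label{holonomy}
\mathbb E\,\norm{\cP(x_1,x_3)\cP(x_3,x_2)-\cP(x_1,x_2)}\le CD^2\int_O\mu .
\end{equation}

\subsection{A weight measuring the field}

Take a maximal $1$-separated set $\{o_\alpha\}$ in $M$, with Voronoi cells $Q_\alpha$. Greek indices run over the cells that meet $\Omega$. We write
$$
\one_\alpha=\one_{Q_\alpha\cap\Omega},\qquad \ab=1+d(o_\alpha,o_\beta),\qquad b_\alpha=(1+d(o_\alpha,\partial\Omega))^{-n-1},
$$
with $d(\cdot,\emptyset)=\infty$. Then $\sum b_\alpha\le C\abs{\partial_1\Omega}$, and there are at most $C(\abs\Omega+\abs{\partial_1\Omega})$ cells.

\medskip\noindent{\it Choice of gauge.}
Choose independent, uniformly distributed points $x_\alpha\in Q_\alpha$. Call $\alpha$ interior if $d(o_\alpha,\partial\Omega)>10$. Over an interior cell we trivialize the bundle by $\cP(\cdot,x_\alpha)$. Over the other cells we use any measurable unitary trivialization. Our Hilbert space becomes $L^2(\Omega;\C^r)$. Let $U_{\alpha\beta}$ be the matrix of $\cP(x_\alpha,x_\beta)$ if $\alpha,\beta$ are interior and $[x_\alpha,x_\beta]$ is defined and lies in $\Omega$, and let $U_{\alpha\beta}=1$ otherwise. Thus $U_{\alpha\alpha}=1$ and $U_{\beta\alpha}=U_{\alpha\beta}^\star=U_{\alpha\beta}^{-1}$. Set $U(x,y)=U_{\alpha\beta}$ on $Q_\alpha\times Q_\beta$.

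Let $D_{\alpha\beta\gamma}=1+\operatorname{diam}\{o_\alpha,o_\beta,o_\gamma\}$ and $\Omega^\circ=\{x\in\Omega:d(x,\partial\Omega)>30\}$. Define
\begin{align*}
u_\alpha&=\sum_{\beta,\gamma}\norm{U_{\alpha\gamma}U_{\gamma\beta}-U_{\alpha\beta}}\,D_{\alpha\beta\gamma}^{-3n-3},\\
e_0(x)&=\one_{\Omega^\circ}(x)\int_{d(x,y)<1}\norm{\cP(x,y)-U(x,y)}\,dy .
\end{align*}

\begin{lemme}\label{gauge}
The points $x_\alpha$ can be chosen so that $\sum u_\alpha+\int e_0\le Cm$.
\end{lemme}

\begin{proof}
We bound the expectation. Terms of $u_\alpha$ with a repeated index vanish. Write $D=D_{\alpha\beta\gamma}$. If $D\le\rho/h$ and $d(o_\alpha,\partial\Omega)\ge20D$, then by \eqref{holonomy} the expectation of $\norm{U_{\alpha\gamma}U_{\gamma\beta}-U_{\alpha\beta}}$ is at most $CD^2\int_{d(\cdot,o_\alpha)\le5D}\mu$. Otherwise this norm is at most $2\le C(hD+b_\alpha D^{n+1})$. For each $\alpha$ there are at most $C2^{2nj}$ pairs $(\beta,\gamma)$ with $2^j\le D<2^{j+1}$. After summation over $\alpha$ they contribute at most $C2^{-j}m$, which is summable in $j$.

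For $x\in Q_\alpha$ and $y\in Q_\beta$, the integrand in $e_0$ is bounded by the sum of the holonomy defects of the triangles $(x,x_\alpha,x_\beta)$ and $(x,x_\beta,y)$; the first is zero if $\alpha=\beta$. Integrating over $x,y$, applying \eqref{holonomy} and summing over neighbouring cells, we get $\mathbb E\int e_0\le C\int\mu$.
\end{proof}

We fix such points from now on.

\medskip\noindent{\it A cut-off.}
A vector potential of an $L^1$ field is not controlled in $L^2$. The next lemma, in the spirit of \cite{MV}, shows that it is controlled outside a small set. Let
$$
\psi(s)=s^{1-n}(1+s)^{-3},\qquad \Psi(s)=\int_s^\infty\psi,
$$
$$
I_1(x)=\int\psi(d(x,z))\mu(z)\,dz,\qquad I_2(x)=\int\Psi(d(x,z))\mu(z)\,dz .
$$
Then $I_2$ is Lipschitz, $\abs{dI_2}\le I_1$, and $\int(I_1+I_2)\le C\int\mu$.

\begin{lemme}\label{potential}
The set $\Sigma=\{I_2\le1\}$ satisfies $\int_\Sigma I_1^2\le C\int\mu$, and $\int_{\Sigma\cap Q_\alpha}(I_1^2+\mu)\le C$ for every $\alpha$.
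\end{lemme}

\begin{proof}
We may assume $\Sigma\neq\emptyset$. By symmetry,
$$
\int_\Sigma I_1^2\le2\iint\mu(y)\mu(z)\int_{x\in\Sigma,\ d(x,y)\le d(x,z)}\psi(d(x,y))\,\psi(d(x,z))\,dx\,dz\,dy .
$$
Let $y'$ be a point of $\Sigma$ nearest to $y$. In the inner integral $d(y',z)\le3d(x,z)$, hence $d(x,z)\ge\frac14(d(x,y)+d(y',z))$. In polar coordinates about $y$, the inner integral is therefore at most
$$
C\int_0^\infty\psi\big(\tfrac14(s+d(y',z))\big)\,ds\le C\,\Psi(d(y',z)).
$$
Integration in $z$ gives $CI_2(y')\le C$, which proves the first claim.

Suppose that $Q_\alpha$ meets $\Sigma$, and let $\mu'$ be the restriction of $\mu$ to the ball of radius $3$ about $o_\alpha$. Then $\int\mu'\le1/\Psi(4)$, and the preceding argument applies to $\mu'$ with the same set $\Sigma$. Since $\psi\le C\Psi$ on $[1,\infty)$, the contribution of $\mu-\mu'$ to $I_1$ is at most $CI_2\le C$ on $\Sigma\cap Q_\alpha$.
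\end{proof}

On $\Omega$ define
$$
\eta=(1-I_2)_+\min\{1,(d(\cdot,\partial\Omega)-31)_+\},\qquad e=e_0+(1-\eta)+\abs{d\eta}+\eta I_1 .
$$
The function $\eta$ is Lipschitz, with compact support in $\Omega^\circ\cap\Sigma$. By the two lemmas $\int_\Omega(e+e^2)\le Cm$, and the integral of $e+e^2+\eta^2\abs q+q_-$ over any cell is at most $C$.

\medskip\noindent{\it The weight.}
Put $w^0_\alpha=h+b_\alpha+u_\alpha+\int\one_\alpha(e+e^2+\mu)$ and, for $0<\delta\le1$,
$$
w^\delta_\alpha=\min\Big\{1,\ \sum_\beta w^0_\beta\,\big(1+\delta\,d(o_\alpha,o_\beta)\big)^{-n-1}\Big\}.
$$
We regard $w^\delta$ as a function that is constant on cells, and we write $w=w^1$. Then
\begin{equation}\label{weight}
0<w\le w^\delta\le1,\qquad \sum_\alpha w^\delta_\alpha\le C_\delta m,\qquad \frac{w^\delta_\alpha}{w^\delta_\beta}\le\big(1+\delta\,d(o_\alpha,o_\beta)\big)^{n+1}.
\end{equation}
All the defects met so far are dominated by $w$:
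\begin{equation}\label{dominate}
\begin{gathered}
h+b_\alpha+\int\one_\alpha\,(e+e^2+\eta^2\abs q+q_-)\le Cw_\alpha,\\
\norm{U_{\alpha\gamma}U_{\gamma\beta}-U_{\alpha\beta}}\le2w_\alpha D_{\alpha\beta\gamma}^{3n+3}.
\end{gathered}
\end{equation}

\subsection{Symbolic calculus}

For an operator $T$ on $L^2(\Omega;\C^r)$ let $T_{\alpha\beta}=\one_\alpha T\one_\beta$. We write
\begin{align*}
T\in\cK&\quad\text{if}\quad\norm{T_{\alpha\beta}}_1\le C_N\ab^{-N}\ \text{ for all }N,\\
T\in\cE&\quad\text{if}\quad\norm{T_{\alpha\beta}}_1\le C_N\,w_\alpha\ab^{-N}\ \text{ for all }N,
\end{align*}
and $T\equiv T'$ if $T-T'\in\cE$. These statements always mean that the constants are uniform in the data and in any parameter that has not been fixed.

Operators in $\cK$ are uniformly bounded, by Schur's test. Both classes are stable under adjoints, under multiplication by bounded functions, and under the derivations
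$$
\ad_jT=i[T,X_j].
$$
They are also stable under conjugation by any positive function $\varrho$ with $\varrho(x)\le C\varrho(y)(1+d(x,y))^C$. Moreover $\cK$ is an algebra, $\cE$ is an ideal in $\cK$, and $\norm E_1\le Cm$ for $E\in\cE$.

A {\it symbol} is the sum of a constant and a Schwartz function on $\R^\nu$. We view $T_xM$ as a subspace of $\R^\nu$. Fix a smooth $\zeta$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. For a Schwartz function $f$ put
$$
k_f(x,y)=\zeta\big(h\,d(x,y)/\rho\big)\,(2\pi)^{-n}\int_{T_xM}e^{-i\xi\cdot\exp_x^{-1}y}f(\xi)\,d\xi .
$$
Let $\Op(f)$ be the operator on $L^2(\Omega;\C^r)$ with kernel $k_f(x,y)U(x,y)$, and let $\Op(c+f)=c+\Op(f)$. Radial symbols are identified with radial functions on $\R^n$, to which $\int\cdot\,d\xi$ and $\Delta_\xi=\sum_{i=1}^n\partial_{\xi_i}^2$ refer. If $f$ is real and radial, $\Op(f)$ is self-adjoint.

\begin{lemme}\label{calculus}
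\begin{enumerate}
\item If $f$ is Schwartz, then $\Op(f)\in\cK$. If it is also radial, then $\Tr\Op(f)=c_\Omega\int f\,d\xi$.
\item For all symbols, $\Op(f)^\star\equiv\Op(\bar f)$ and $\Op(f_1)\Op(f_2)\equiv\Op(f_1f_2)$. The kernel of the last difference is $O(w(x)(1+d(x,y))^{-N})$ for all $N$.
\item If $a$ is radial, then $\ad_j\Op(a)\equiv\Op(\partial_ja)$ and $\sum_j\ad_j^2\Op(a)\equiv\Op(\Delta_\xi a)$.
\end{enumerate}
These statements are uniform on bounded sets of symbols.
\end{lemme}

\begin{proof}
We may assume that the symbols are Schwartz. The kernel $k_f$ and all its derivatives are $O((1+d)^{-N})$. By the scalar semiclassical calculus on $M$ \cite[Chapter 14]{Zw}, read in rescaled units, each of
\begin{equation}\label{scalar}
\begin{gathered}
k_{f_1}\circ k_{f_2}-k_{f_1f_2},\qquad k_f^\star-k_{\bar f},\qquad (\operatorname{grad}X_j)_x\,k_f-k_{i\xi_jf},\\
i(X_j(y)-X_j(x))k_a-k_{\partial_ja},\qquad \abs{X(y)-X(x)}^2k_a+k_{\Delta_\xi a}
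\end{gathered}
\end{equation}
is $O(h(1+d)^{-N})$ with all derivatives. Indeed these kernels vanish in $\R^n$; in normal coordinates at $x$, the metric and $X$ differ from their Euclidean models by $h$ times a polynomially growing function; and $\zeta$ acts only where the kernels are $O(h^\infty)$.

The trace norm of a block of a smooth kernel is bounded by finitely many derivatives of the kernel near that block. This gives everything except the product rule. For the product rule, note that
$$
(\Op(f_1)\Op(f_2))_{\alpha\beta}=\sum_\gamma U_{\alpha\gamma}U_{\gamma\beta}\otimes(\one_\alpha k_{f_1}\one_\gamma)(\one_\gamma k_{f_2}\one_\beta).
$$
We replace $U_{\alpha\gamma}U_{\gamma\beta}$ by $U_{\alpha\beta}$, then $\sum_\gamma\one_\gamma=\one_\Omega$ by $\one_M$, then $k_{f_1}\circ k_{f_2}$ by $k_{f_1f_2}$. Both pointwise and in trace norm, the three errors are at most $C_N\ab^{-N}$ times $w_\alpha$, $b_\alpha$ and $h$ respectively. We conclude by \eqref{dominate}.
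\end{proof}

\subsection{Comparison of quadratic forms}

We say that a real radial symbol $a$ is {\it admissible} if
$$
a=\abs\xi^2-1\ \text{ for }\abs\xi\le2,\qquad a>0\ \text{ for }\abs\xi\ge2,\qquad a-c\in C_c^\infty\ \text{ for some }c>0 .
$$
A {\it model operator} is a self-adjoint operator $G\equiv\Op(a)$, where $a$ is admissible and independent of the data. We denote by $n_-(G)$ the number of its negative eigenvalues and by $n_0(G)$ the dimension of its kernel.

\begin{prop}\label{compare}
There are model operators $G_+$ and $G_-$ such that
$$
n_-(G_+)\le\cN(1)\le n_-(G_-)+n_0(G_-)+Cm .
$$
\end{prop}

\begin{proof}
Call an operator {\it regular} if its kernel is $O((1+d)^{-N})$ for all $N$, and {\it thin} if it has the form $(e+w)K$ with $K$ regular. If $K,K'$ are regular and $\int\one_\alpha\abs\phi\le Cw_\alpha$ for all $\alpha$, then
\begin{equation}\label{thin}
K\phi K'\in\cE .
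\end{equation}
To see this, write each block as an integral, over the middle variable, of operators of rank at most $r$. By \eqref{dominate}, it follows that $KT$ and $T^\star T'$ belong to $\cE$ when $K$ is regular and $T,T'$ are thin.

\smallskip
{\it Step 1: smoothing operators.}
Let $\theta_0$ be the Fourier transform of a smooth radial probability density supported in the unit ball of $\R^n$. Choose $c_1,c_2>0$ so that $\theta_0\ge\frac12$ for $\abs\xi\le2c_1$ and $1-\theta_0\ge c_2$ for $\abs\xi\ge c_1$. Let $0\le\chi_0\le1$ be smooth and radial, equal to $1$ for $\abs\xi\le c_1$ and to $0$ for $\abs\xi\ge2c_1$. For a constant $\eps\le\min\{1,c_1/2\}$, fixed in Step 4, set
$$
\theta(\xi)=\theta_0(\eps\xi),\qquad\chi(\xi)=\chi_0(\eps\xi),\qquad\Pi=\Op(\chi).
$$
If $f$ is a polynomial, $k_{f\theta}$ is supported in $\{d\le\eps\}$, and we define
$$
\Av(f)u(x)=\int k_{f\theta}(x,y)\cP(x,y)u(y)\,dy\quad(x\in\Omega^\circ),\qquad J_f=\eta\Av(f)\Op(\chi/\theta).
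$$
The range of $J_f$ consists of Lipschitz sections with compact support in $\Omega$. We claim that
\begin{equation}\label{intertwine}
J_f-\Op(f\chi)\quad\text{and}\quad D_jJ_f-\Op(i\xi_jf\chi)\quad\text{are thin.}
\end{equation}
In $J_f$, replace $\Av(f)$ by $\Op(f\theta)$, then $\eta$ by $1$, then the product of the two operators by $\Op(f\chi)$. The errors are regular operators multiplied on the left by $e_0$, $1-\eta$ and $w$. This proves the first claim.

In $D_jJ_f$ the derivative falls on $\eta$, on $k_{f\theta}$ or on $\cP$. The first term is thin. By \eqref{scalar}, the second is $J_{i\xi_jf}$ plus a thin operator. For the third, let $z=\pi((1-t)X(x)+tX(y))$. Proposition \ref{facts}(2) gives $\norm{\nabla_x\cP(x,y)}\le Cd(x,y)\int_0^1\mu(z)\,dt$. Changing variables from $y$ to $z$ by \eqref{geom},
$$
\int_{d(x,y)<1}\norm{\nabla_x\cP}\,dy\le C\int_{d(x,z)<2}\mu(z)\,d(x,z)\int_{d(x,z)/2}^1t^{-n-1}\,dt\,dz\le CI_1(x).
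$$
Since $\eta I_1\le e$, this proves \eqref{intertwine}.

\smallskip
{\it Step 2: the lower bound.}
Let $J=J_1$ and $\mathfrak q(u)=\int(\abs{\nabla^Au}^2+(q-1)\abs u^2)$. Since $J$ is $\eta$ times a regular operator, $J^\star qJ\in\cE$ by \eqref{thin}. By \eqref{intertwine} and Lemma \ref{calculus},
$$
\mathfrak q(Ju)+\norm{(1-\Pi)u}^2=\scal{G_+u}u,\qquad G_+\equiv\Op\big((\abs\xi^2-1)\chi^2+(1-\chi)^2\big).
$$
This symbol is admissible. On the negative spectral subspace of $G_+$, the form $\mathfrak q(J\,\cdot)$ is negative definite; in particular $J$ is injective there. The min-max principle gives $n_-(G_+)\le\cN(1)$.

\smallskip
{\it Step 3: a Poincar\'e inequality.}
Let $v$ belong to the form domain. For $x\in\Omega^\circ$ and $z$ as above,
$$
\abs{v(x)-\cP(x,y)v(y)}\le Cd(x,y)\int_0^1\abs{\nabla^Av}(z)\,dt .
$$
Moreover $0\le k_\theta\le C\eps^{-n}\one_{d\le\eps}$ and $\int k_\theta\,dy=1+O(\eps)$. We apply the Cauchy--Schwarz inequality and change variables to $z$, from $x$ if $t\le\frac12$ and from $y$ otherwise. This gives
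$$
\norm{\one_{\Omega^\circ}(v-\Av(1)v)}\le C_0\,\eps\,(\norm{\nabla^Av}+\norm v),
$$
with $C_0$ independent of $\eps$. By the spectral theorem, $\norm{v-e^{-\eps^2H_{A,0}}v}\le\eps\norm{\nabla^Av}$. The operator
$$
Y=\one_{\Omega^\circ}\Av(1)+\one_{\Omega\setminus\Omega^\circ}\,e^{-\eps^2H_{A,0}}-\Op(\theta)
$$
satisfies $\norm Y_2^2\le C_\eps(\int e_0+\abs{\Omega\setminus\Omega^\circ})\le C_\eps m$, by Proposition \ref{facts}(1). Hence $\norm{Yv}\le\eps\norm v$ on a subspace $\mathcal V$ of codimension at most $C_\eps m$. Consequently there is $c_3>0$, independent of $\eps$, such that
\begin{equation}\label{poincare}
\norm{\nabla^Av}^2\ge c_3\eps^{-2}\norm{(1-\Op(\theta))v}^2-\norm v^2\qquad\text{if }v\in\mathcal V .
\end{equation}

{\it Step 4: the upper bound.}
Let $u$ be in the form domain, and suppose that $v=u-Ju$ lies in $\mathcal V$. This imposes at most $C_\eps m$ linear conditions on $u$. Below, $E$ denotes various self-adjoint elements of $\cE$. With $Z_j=J_{i\xi_j}$,
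$$
\norm{\nabla^Au}^2=\sum_j\Big(\norm{D_ju-Z_ju}^2+2\re\scal{D_j^\star Z_ju}u-\norm{Z_ju}^2\Big).
$$
By \eqref{intertwine}, $\sum Z_j^\star Z_j\equiv\Op(\abs\xi^2\chi^2)$, and $\sum D_j^\star Z_j=\Op(\abs\xi^2\chi)+T$ with $T$ thin. Splitting $u=\Pi u+(1-\Pi)u$, and using \eqref{thin} and $q_-\le1$, we find
$$
2\re\scal{Tu}u+\int q\abs u^2\ge-3\norm{(1-\Pi)u}^2-\scal{Eu}u .
$$
The operators $D_jJ-Z_j$ and $J-\Pi$ are thin, so \eqref{poincare} gives
\begin{align*}
\sum_j\norm{D_ju-Z_ju}^2&\ge\tfrac12\norm{\nabla^Av}^2-\scal{Eu}u\\
&\ge\frac{c_3}{4\eps^2}\norm{(1-\Op(\theta))(1-\Pi)u}^2-\norm{(1-\Pi)u}^2-\scal{Eu}u .
\end{align*}
Altogether $\mathfrak q(u)\ge\scal{G_-u}u$, where $G_-$ is self-adjoint, $G_-\equiv\Op(a_-)$ and
$$
a_-=\abs\xi^2(2\chi-\chi^2)-1+(1-\chi)^2\Big(\frac{c_3}{4\eps^2}(1-\theta)^2-4\Big).
$$
For $\abs\xi\le c_1/\eps$ we have $a_-=\abs\xi^2-1$. Elsewhere
$$
a_-\ge\eps^{-2}\big(c_1^2\chi+\tfrac14c_3c_2^2(1-\chi)^2\big)-5 .
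$$
We fix $\eps$ so small that this is positive. Then $a_-$ is admissible, and the min-max principle completes the proof.
\end{proof}

\section{Eigenvalue bounds for the model operator}\label{model}

This section is devoted to the following estimate.

\begin{thm}\label{modelthm}
Every model operator satisfies $\abs{n_-(G)-c_\Omega\omega_n}+n_0(G)\le Cm$.
\end{thm}

\subsection{The damped resolvent}

Write $G=c+K$ with $K\in\cK$, and put $P_j=\ad_jG$. The $P_j$ are self-adjoint elements of $\cK$. By Lemma \ref{calculus},
\begin{equation}\label{relations}
\begin{gathered}
P_j\equiv\Op(\partial_ja),\qquad [G,P_j]\equiv0,\\
\sum_jP_j^2\equiv\Op(\abs{\nabla a}^2),\qquad\sum_j\ad_jP_j\equiv\Op(\Delta_\xi a).
\end{gathered}
\end{equation}
For $\Lambda\ge1$ define
$$
W=\Lambda w^\delta,\qquad V=W^{1/2},\qquad\sigma_j=V^{-1}[G-iW,P_j]V^{-1}.
$$
By \eqref{weight}, $\abs{W_\alpha-W_\beta}\le C\delta\ab^{n+1}V_\alpha V_\beta$. Together with \eqref{relations}, this gives
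$$
\norm{(\sigma_j)_{\alpha\beta}}_1\le C_N(\Lambda^{-1}+\delta)\ab^{-N},
$$
with $C_N$ independent of $\Lambda$ and $\delta$. We fix $\Lambda$ and $\delta$ so that
\begin{equation}\label{small}
\sum_j\norm{\sigma_j}^2\le\frac1{16}.
\end{equation}
From now on we enlarge $\cE$ by using $W$ in place of $w$ in its definition. Its properties persist, and now $\cE=V\cK V=W\cK=\cK W$.

Unless stated otherwise, $z=it$ with $0\le t\le\frac12$. For functions of $z$, a prime denotes $\partial_z$. Let
$$
R=(G-iW-z)^{-1},\qquad S=VRV.
$$
We have $\im R=R^\star(W+t)R$. Hence $u=Rf$ satisfies
\begin{equation}\label{energy}
\norm{(W+t)^{1/2}u}^2\le\abs{\scal fu}.
\end{equation}
In particular $\norm S\le1$, and $\norm S<1$ if $t>0$.

The operators below are sums of a multiplication operator and a trace class operator. Such a decomposition is unique, and we call the second summand the {\it compact part}. Thus $R=R_\infty+\tilde R$ and $S=S_\infty+\tilde S$, where
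$$
R_\infty=(c-iW-z)^{-1},\qquad\tilde R=-RKR_\infty,\qquad S_\infty=WR_\infty,\qquad\tilde S=V\tilde RV .
$$
Since $\norm{S_\infty}\le1$, we have $\norm{\tilde S}\le2$.

\begin{lemme}\label{local}
We have $\norm{R_{\beta\alpha}}\le C\ab$. Consequently, for $E\in\cE$ and for any function $\phi$ bounded by $C$,
\begin{equation}\label{traces}
\abs{\Tr(ER)}+\abs{\Tr(\phi\tilde S)}+\norm{\tilde S}_2^2\le Cm .
\end{equation}
\end{lemme}

\begin{proof}
Let $f=\one_\alpha f$ and $u=Rf$. For $L\ge1$ put
$$
y=\frac{X-X(o_\alpha)}L,\qquad s=\sqrt{1+\abs y^2},\qquad\varrho=\frac1s,\qquad\varphi_j=\frac{y_j}{1+s},\qquad\cM=\sum_j\varphi_jP_j .
$$
The matrix $\varphi_{jk}=\partial\varphi_j/\partial y_k$ is symmetric, with eigenvalues $\frac1{1+s}$ and $\frac1{s(1+s)}$. It is therefore bounded below by $\varrho^2/2$. The second derivatives of $\varphi_j$ in $y$ are $O(\varrho^2)$. Expanding $\varphi_j$ to first order in $y$ in each block, we get
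$$
i[G,\varphi_j]=L^{-1}\sum_kP_k\varphi_{jk}+L^{-2}\varrho K_j\varrho,
$$
with $K_j\in\cK$ uniformly in $L$ and $\alpha$. Since $[G,P_j]\in\cE$, it follows that
\begin{equation}\label{morawetz}
\re\scal{i[G,\cM]u}u\ge\frac1{2L}\sum_j\norm{\varrho P_ju}^2-\frac C{L^2}\norm{\varrho u}^2-C\norm{Vu}^2 .
\end{equation}
On the other hand $Gu=f+i(W+t)u$, and $\cM,\cM^\star$ remain bounded after conjugation by $\varrho$ or by $(W+t)^{1/2}$. As $\varrho\ge\frac12$ on $Q_\alpha$, inequality \eqref{energy} shows that $\norm{(W+t)^{1/2}u}^2$ and the left-hand side of \eqref{morawetz} are at most $C\norm f\norm{\varrho u}$. Hence
$$
\sum_j\norm{\varrho P_ju}^2\le CL^{-1}\norm{\varrho u}^2+CL\norm f\norm{\varrho u}.
$$
The function $b=(a^2+\abs{\nabla a}^2)^{-1}$ is a symbol, and $1\equiv\Op(ba)G+\sum\Op(b\,\partial_ja)P_j$. Therefore
$$
\norm{\varrho u}^2\le C\sum_j\norm{\varrho P_ju}^2+C\norm f^2+C\norm f\norm{\varrho u}.
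$$
These constants do not depend on $L$. Fixing $L$ large gives $\norm{\varrho u}\le C\norm f$, which implies the first claim.

Summing over blocks we obtain $\abs{\Tr(ER)}\le Cm$, and $\Tr(\phi\tilde S)$ is of this form. Finally, the operator $E=KR_\infty WR_\infty^\star K\in\cE$ is nonnegative, so
$$
\norm{\tilde S}_2^2=\Tr(ER^\star WR)\le\im\Tr(ER)\le Cm .\qedhere
$$
\end{proof}

We shall also use two divisions of symbols. As $a=\abs\xi^2-1$ for $\abs\xi\le2$, and $a$ is bounded away from zero elsewhere, we have
\begin{equation}\label{division}
\abs{\nabla a}^2=4(1+z)+(a-z)f_1,\qquad\Delta_\xi a=2n+(a-z)f_2,
\end{equation}
where $f_1,f_2$ are radial symbols, bounded uniformly in $t\in[0,\frac12]$.

\subsection{A square function estimate}

The next proof imitates the computation of the Littlewood--Paley $g$-function by Green's formula \cite[Chapter IV]{St}. The operator $S$ is almost harmonic with respect to $t$ and the derivations $\ad_j$. The main error is quadratic in its gradient, with a coefficient that is small by \eqref{small}.

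\begin{lemme}\label{square}
$\displaystyle\int_0^{1/4}t\,\norm{\tilde S'(it)}_2^2\,dt\le Cm$.
\end{lemme}

\begin{proof}
Since $W$ commutes with $X_j$,
$$
\ad_jR=-RP_jR,\qquad\ad_j^2R=2RP_jRP_jR-R(\ad_jP_j)R .
$$
Also $S'=VR^2V$, $S''=2VR^3V$, and
\begin{equation}\label{commute}
P_jR-RP_j=RV\sigma_jVR .
\end{equation}
Moving the middle resolvent to the right with \eqref{commute} gives
$$
VRP_jRP_jRV=VRP_j^2R^2V+(\ad_jS)\,\sigma_jS' .
$$
By \eqref{relations} and \eqref{division},
\begin{align*}
\sum_jP_j^2&=4(1+z)+R^{-1}\Op(f_1)+VK_1V,\\
\sum_j\ad_jP_j&=2n+R^{-1}\Op(f_2)+VK_2V,
\end{align*}
where each $K_i$ is a bounded constant plus an element of $\cK$. Substituting, we obtain the identity
\begin{equation}\label{elliptic}
\sum_j\ad_j^2S=4(1+z)S''+2\sum_j(\ad_jS)\,\sigma_jS'+Y_1S'+Y_2S,
\end{equation}
with
$$
Y_1=2V\Op(f_1)V^{-1}+2SK_1-2n,\qquad Y_2=-V\Op(f_2)V^{-1}-SK_2 .
$$

We now take compact parts. Note that $\ad_jS=\ad_j\tilde S$, and put
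$$
x=\norm{\tilde S'}_2,\qquad y=\Big(\sum_j\norm{\ad_j\tilde S}_2^2\Big)^{1/2}.
$$
The $Y_i$ are bounded. By \eqref{traces}, the compact part of $Y_i$ is the sum of an element of $\cK$ and an operator of Hilbert--Schmidt norm at most $C\sqrt m$. The functions $S_\infty$ and $S_\infty'$ are $O(W)$, and $\norm E_2^2\le\norm E\norm E_1\le Cm$ for $E\in\cE$. Hence \eqref{elliptic} gives
$$
4(1+z)\tilde S''=\sum_j\ad_j^2\tilde S-2\sum_j(\ad_j\tilde S)\,\sigma_j\tilde S'+T,\qquad\norm T_2\le C(x+y+\sqrt m).
$$
Let $\Phi(t)=\norm{\tilde S(it)}_2^2$, so that $0\le\Phi\le Cm$ and
$$
\frac{d^2\Phi}{dt^2}=2x^2-2\re\Tr(\tilde S^\star\tilde S'').
$$
Each $\ad_j$ is skew-adjoint for the Hilbert--Schmidt scalar product, so $\sum_j\Tr(\tilde S^\star\ad_j^2\tilde S)=-y^2$. By \eqref{small} and the operator norm bound $\norm{\tilde S}\le2$,
$$
\Big|\sum_j\Tr\big(\tilde S^\star(\ad_j\tilde S)\,\sigma_j\tilde S'\big)\Big|\le\tfrac12xy .
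$$
Since $\abs{1+z}\ge1$ and $\re(1+z)^{-1}\ge\frac45$, we conclude that
$$
\frac{d^2\Phi}{dt^2}\ge2x^2+\tfrac25y^2-\tfrac12xy-C\sqrt m\,(x+y+\sqrt m)\ge x^2-Cm .
$$
The lemma follows, because
$$
\int_0^{1/2}t\,(\tfrac12-t)\frac{d^2\Phi}{dt^2}\,dt=\tfrac12\Phi(0)+\tfrac12\Phi(\tfrac12)-2\int_0^{1/2}\Phi\,dt\le Cm .\qedhere
$$
\end{proof}

\subsection{A sum rule}

For $t>0$ set
$$
\tau(z)=\Tr\tilde R,\qquad\tau_0(z)=c_\Omega\int\Big(\frac1{a-z}-\frac1{c-z}\Big)d\xi .
$$

\begin{lemme}\label{sumrule}
$\displaystyle\int_0^{1/4}\abs{\tau(it)-\tau_0(it)}\,dt\le Cm$.
\end{lemme}

\begin{proof}
Suppose that a radial $f\in C_c^\infty$ is written as $f=s+(a-z)f_\ast$, where the constant $s$ and the symbol $f_\ast$ stay in bounded sets. Then $f_\ast=-s/(c-z)+f_0$ with $f_0\in C_c^\infty$. Since $\Op(f)\equiv s+\Op(f_\ast)(G-z)$ and $(G-z)R=1+iWR$, taking compact parts gives
$$
\Op(f)R=s\tilde R+\Op(f_0)-\frac{is}{c-z}W\tilde R+ER,\qquad E\in\cE .
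$$
By \eqref{traces}, the trace of this operator is $s\tau+c_\Omega\int f_0\,d\xi+O(m)$. On the other hand $c_\Omega\int f(a-z)^{-1}d\xi=s\tau_0+c_\Omega\int f_0\,d\xi$. Thus
\begin{equation}\label{reduce}
\Tr(\Op(f)R)-c_\Omega\int\frac f{a-z}\,d\xi=s\,(\tau-\tau_0)+O(m).
\end{equation}
Define
$$
Z(z)=\sum_j\Tr(P_j^2R)-c_\Omega\int\frac{\abs{\nabla a}^2}{a-z}\,d\xi .
$$
By \eqref{relations}, \eqref{division} and \eqref{reduce},
\begin{equation}\label{Z}
Z=4(1+z)(\tau-\tau_0)+O(m).
\end{equation}
At $z=i/4$ we may also apply \eqref{reduce} with $s=0$, so $Z(i/4)=O(m)$.

Next we compute $Z'$. From $\Tr\ad_j(P_jR)=0$ and from \eqref{commute} we get
\begin{gather*}
\Tr(P_jRP_jR)=\Tr((\ad_jP_j)R),\\
2\Tr(P_jRP_jR)-2\Tr(P_j^2R^2)=\Tr\big([P_j,R]^2\big)=\Tr\big((\sigma_jS')^2\big).
\end{gather*}
As $\sigma_jS_\infty'\in\cE$, the last trace is $O(\norm{\tilde S'}_2^2+m)$. Integration by parts gives $\int\abs{\nabla a}^2(a-z)^{-2}d\xi=\int(\Delta_\xi a)(a-z)^{-1}d\xi$. Therefore
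$$
Z'=\Tr(\Op(\Delta_\xi a)R)-c_\Omega\int\frac{\Delta_\xi a}{a-z}\,d\xi+O\big(\norm{\tilde S'}_2^2+m\big).
$$
Using \eqref{reduce} with $s=2n$, and then \eqref{Z}, we obtain $\abs{Z'}\le C(\abs Z+\norm{\tilde S'}_2^2+m)$. By Gronwall's inequality, started at $t=\frac14$,
$$
\abs{Z(it)}\le Cm+C\int_t^{1/4}\norm{\tilde S'(it')}_2^2\,dt' .
$$
We integrate in $t$ and apply Lemma \ref{square} and \eqref{Z}.
\end{proof}

\subsection{Proof of Theorem \ref{modelthm}}

For $z=it$ with any $t>0$, let $\tau_G(z)=\Tr\big((G-z)^{-1}-(c-z)^{-1}\big)$. For real $s$ we have $\int_0^\infty\re(s-it)^{-1}dt=\frac\pi2\operatorname{sgn}s$. As $G-c$ is of trace class, we may sum over the eigenvalues of $G$, and we obtain
\begin{equation}\label{formula}
n_-(G)+\tfrac12n_0(G)-c_\Omega\omega_n=-\frac1\pi\int_0^\infty\re(\tau_G-\tau_0)(it)\,dt .
\end{equation}

For $t\ge\frac14$, the symbols $t^2\big((a-z)^{-1}-(c-z)^{-1}\big)$ form a bounded set. By Lemma \ref{calculus},
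$$
\norm{(G-z)\Op((a-z)^{-1})-1}_1\le Cm/t,
$$
and hence $\abs{\tau_G-\tau_0}\le Cm/t^2$. This range contributes $O(m)$ to \eqref{formula}.

In view of Lemma \ref{sumrule}, it remains to compare $\tau_G$ with $\tau$ for $0<t\le\frac14$. We use the perturbation determinant of
$$
\Xi=(1+iS_\infty)^{-1}(1+iS)=1+i\,\frac{c-iW-z}{c-z}\,\tilde S .
$$
By \eqref{traces}, for $0\le t\le\frac14$,
\begin{equation}\label{xi}
\abs{\Tr(\Xi-1)}+\norm{\Xi-1}_2^2\le Cm .
\end{equation}
We have $1+iS=V^{-1}(G-z)RV$, $\ 1+iS_\infty=(c-z)R_\infty$ and $R=R_\infty(1+KR_\infty)^{-1}$. Hence, for $t>0$,
$$
\det\Xi=\frac{\det(1+K/(c-z))}{\det(1+KR_\infty)},\qquad\partial_z\log\det\Xi=\tau-\tau_G .
$$
If $t>0$ and $s\ge0$, then $\norm{S+sS_\infty}<1+s$, so $\Xi+s$ is invertible. The principal logarithm of $\Xi$ is therefore defined, and $\Theta(t)=\im\Tr\log\Xi(it)$ satisfies
$$
\frac{d\Theta}{dt}=\re(\tau-\tau_G)(it).
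$$
Now $\Theta$ is the sum of the principal arguments of the eigenvalues of $\Xi$, and
$$
\abs{\arg y-\im(y-1)}\le C\abs{y-1}^2\qquad\text{for all }y\in\C\setminus(-\infty,0].
$$
Proposition \ref{facts}(3) and \eqref{xi} give $\abs{\Theta(t)}\le Cm$ on $(0,\frac14]$. Thus $\int_0^{1/4}\re(\tau-\tau_G)\,dt=O(m)$, and the right-hand side of \eqref{formula} is $O(m)$.

Finally, if $Gu=0$, then $R(0)Wu=iu$, so that $\Xi(0)Vu=0$. Hence $n_0(G)\le\norm{\Xi(0)-1}_2^2\le Cm$. \qed

\section{Bounds for the eigenvalues of $H_{A,q}$}\label{last}

\subsection{Proof of Theorems \ref{main} and \ref{count}}

Proposition \ref{compare} and Theorem \ref{modelthm} give \eqref{goal}, which is Theorem \ref{count}.

We return to the original metric. Let $\Omega$ be Lipschitz and $q\ge0$, and write
$$
\cF=\int_\Omega(\abs B+q),\qquad\lambda_k=\lambda_k(H_{A,q}),\qquad\Lambda_k=\mathcal W_n\Big(\frac k{r\abs\Omega}\Big)^{2/n}.
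$$
Constants may now depend on $\Omega$. We have $\abs{\partial_s\Omega}\le Cs$ for $s\le1$.

If $\lambda_k\le1$, then $k\le\cN(1)\le C(1+\cF)$. Hence $\Lambda_k\le C(1+\cF)$, and \eqref{mainineq} holds.

If $\lambda_k>1$, we apply \eqref{countineq} at $\lambda_k$ and at $\lambda\uparrow\lambda_k$. This gives
$$
\abs{\lambda_k^{n/2}-\Lambda_k^{n/2}}\le C\lambda_k^{n/2-1}\big(\sqrt{\lambda_k}+\cF\big).
$$
Since $n\ge2$, the left-hand side is at least $\lambda_k^{n/2-1}\abs{\lambda_k-\Lambda_k}$. Therefore
$$
\abs{\lambda_k-\Lambda_k}\le C\big(\sqrt{\Lambda_k}+\sqrt{\abs{\lambda_k-\Lambda_k}}+\cF\big),
$$
and \eqref{mainineq} follows. \qed

\subsection{A few consequences}

\begin{cor}
Let $\Omega$ be Lipschitz, $q\ge0$ and $\cF=\int_\Omega(\abs B+q)$. For every $k\ge1$:
\begin{enumerate}
\item $\lambda_{k+1}(H_{A,q})-\lambda_k(H_{A,q})\le C(k^{1/n}+\cF)$;
\item the multiplicity of $\lambda_k(H_{A,q})$ is at most $C\big(k^{1-1/n}+k^{1-2/n}\cF+\cF^{n/2}\big)$.
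\end{enumerate}
For $q$ of arbitrary sign, with mean value $\bar q$,
$$
\lambda_k(H_{A,q})\le\mathcal W_n\Big(\frac k{r\abs\Omega}\Big)^{2/n}+\bar q+C\Big(k^{1/n}+\int_\Omega\big(\abs B+\abs{q-\bar q}\big)\Big).
$$
Here $C=C(M,g,\Omega,r)$.
\end{cor}

\begin{proof}
The first assertion follows from \eqref{mainineq}. By \eqref{countineq}, the multiplicity is at most $C(\lambda^{(n-1)/2}+\lambda^{n/2-1}\cF)$, where $\lambda=\max\{1,\lambda_k\}\le C(k^{2/n}+\cF)$. For the last inequality, use $q\le\bar q+(q-\bar q)_+$.
\end{proof}

For $k=1$ on a closed surface, bounds on the eigenvalue and on its multiplicity in terms of $\int\abs B$ are the subject of \cite{Er}. The corollary provides such bounds in every dimension and for every index.

Applying Theorem \ref{count} to the potential $A/\hbar$ at the energy $\hbar^{-2}$, we get the semiclassical Weyl law with sharp remainder and with no dependence on the regularity of the field.

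\begin{cor}
Let $\Omega$ be Lipschitz, let $A$ be a real $1$-form and let $0<\hbar\le1$. The number of eigenvalues of $(\hbar d-iA)^\star(\hbar d-iA)$ in $[0,1]$ differs from $(2\pi\hbar)^{-n}\omega_n\abs\Omega$ by at most
$$
C(M,g,\Omega)\,\hbar^{1-n}\Big(1+\int_\Omega\abs{dA}\Big).
$$
\end{cor}

For Dirichlet conditions in $\R^n$, inequality \eqref{countineq} is invariant under dilations, so it holds for all $\lambda>0$. Applying it to large cubes gives the following.

\begin{cor}
Let $A$ be a smooth real $1$-form on $\R^n$. Let $\cN_L$ be the Dirichlet counting function of $H_{A,0}$ on the centred cube of side $L$, and let $\beta$ be the upper limit, as $L\to\infty$, of the mean of $\abs B$ over this cube. Then, for all $\lambda>0$,
$$
\limsup_{L\to\infty}\Big|\frac{\cN_L(\lambda)}{L^n}-\frac{\omega_n}{(2\pi)^n}\lambda^{n/2}\Big|\le C_n\,\beta\,\lambda^{n/2-1}.
$$
\end{cor}

In particular this bounds the integrated density of states of every periodic or ergodic magnetic field.

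\subsection{Sharpness}

{\it The exponent $1/n$.} On the round sphere with $A=0$ and $q=0$, consecutive distinct eigenvalues differ by an amount comparable to $k^{1/n}$. So this term cannot be reduced.

\medskip\noindent
{\it Flat tori.} On a flat $2$-torus of unit area, take a line bundle of degree $d\ge1$ with constant field, so that $\int\abs B=2\pi d$. The eigenvalues are the Landau levels $2\pi d(2j-1)$, $j\ge1$, each of multiplicity $d$. As $\mathcal W_2=4\pi$, we have
$$
\mathcal W_2\,k-\lambda_k=\int\abs B\qquad\text{whenever $d$ divides $k$.}
$$
The linear term in \eqref{mainineq} is thus attained arbitrarily high in the spectrum.

\medskip\noindent
{\it The $L^1$ norm.} Consider first a unit square carrying a nonnegative radial field of integral $\pi$, supported in a concentric disc of radius less than $\frac14$. On the circles $\frac14<\abs x<\frac12$ the flux is one half. Hence $\int\abs{\nabla^Au}^2\ge\int_{1/4<\abs x<1/2}\abs u^2$. Together with $\abs{d\abs u}\le\abs{\nabla^Au}$ and the Poincar\'e inequality, this bounds the first Neumann eigenvalue below by some $c>0$ that does not depend on the field.

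Now divide the unit square into $j^2$ equal squares and place a rescaled copy of such a field in each. By Neumann bracketing $\lambda_1\ge cj^2$, while $\int\abs B=\pi j^2$. As the discs shrink, $\int\abs B^p\to0$ for every $p<1$. Taking the product with a cube gives the same example in any dimension. So, even for $k=1$ and the trivial line bundle, the dependence on $\int\abs B$ in \eqref{mainineq} cannot be sublinear, and $L^1$ cannot be replaced by $L^p$ with $p<1$.

\begin{thebibliography}{99}

\bibitem{Av} V.~G. Avakumovi\'c. \"Uber die Eigenfunktionen auf geschlossenen Riemannschen Mannigfaltigkeiten. {\em Math. Z.}, 65:327--344, 1956.

\bibitem{BI} M.~Bronstein and V.~Ivrii. Sharp spectral asymptotics for operators with irregular coefficients. I. Pushing the limits. {\em Comm. Partial Differential Equations}, 28:83--102, 2003.

\bibitem{CEIS} B.~Colbois, A.~El~Soufi, S.~Ilias, and A.~Savo. Eigenvalues upper bounds for the magnetic Schr\"odinger operator. {\em arXiv:1709.09482}, 2017.

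\bibitem{CLPS} B.~Colbois, C.~L\'ena, L.~Provenzano, and A.~Savo. Geometric bounds for the magnetic Neumann eigenvalues in the plane. {\em arXiv:2305.02686}, 2023.

\bibitem{Co} R.~Courant. \"Uber die Eigenwerte bei den Differentialgleichungen der mathematischen Physik. {\em Math. Z.}, 7:1--57, 1920.

\bibitem{Er} L.~Erd\H os. Spectral shift and multiplicity of the first eigenvalue of the magnetic Schr\"odinger operator in two dimensions. {\em Ann. Inst. Fourier}, 52:1833--1874, 2002.

\bibitem{FL} R.~L. Frank and S.~Larson. Riesz means asymptotics for Dirichlet and Neumann Laplacians on Lipschitz domains. {\em arXiv:2407.11808}, 2024.

\bibitem{FS} R.~L. Frank and J.~Sabin. Sharp Weyl laws with singular potentials. {\em Pure Appl. Anal.}, 5:85--144, 2023.

\bibitem{HaS} E.~M. Harrell and J.~Stubbe. On trace identities and universal eigenvalue estimates for some partial differential operators. {\em Trans. Amer. Math. Soc.}, 349:1797--1809, 1997.

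\bibitem{HR} B.~Helffer and D.~Robert. Calcul fonctionnel par la transformation de Mellin et op\'erateurs admissibles. {\em J. Funct. Anal.}, 53:246--268, 1983.

\bibitem{HSU} H.~Hess, R.~Schrader, and D.~A. Uhlenbrock. Domination of semigroups and generalization of Kato's inequality. {\em Duke Math. J.}, 44:893--904, 1977.

\bibitem{Ho} L.~H\"ormander. The spectral function of an elliptic operator. {\em Acta Math.}, 121:193--218, 1968.

\bibitem{HuS} X.~Huang and C.~D. Sogge. Weyl formulae for Schr\"odinger operators with critically singular potentials. {\em Comm. Partial Differential Equations}, 46:2088--2133, 2021.

\bibitem{Iv} V.~Ivrii. Sharp spectral asymptotics for magnetic Schr\"odinger operator with irregular potential. {\em arXiv:math/0603119}, 2006.

\bibitem{MV} V.~G. Maz'ya and I.~E. Verbitsky. Capacitary inequalities for fractional integrals, with applications to partial differential equations and Sobolev multipliers. {\em Ark. Mat.}, 33:81--115, 1995.

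\bibitem{Mi} S.~Mikkelsen. Sharp semiclassical spectral asymptotics for local magnetic Schr\"odinger operators on $\R^d$ without full regularity. {\em arXiv:2309.03716}, 2023.

\bibitem{Ne} G.~Nenciu. On asymptotic perturbation theory for quantum mechanics: almost invariant subspaces and gauge invariant magnetic perturbation theory. {\em J. Math. Phys.}, 43:1273--1298, 2002.

\bibitem{Ou} E.~M. Ouhabaz. {\em Analysis of heat equations on domains}. Princeton University Press, 2005.

\bibitem{PV} B.~Perthame and L.~Vega. Morrey--Campanato estimates for Helmholtz equations. {\em J. Funct. Anal.}, 164:340--355, 1999.

\bibitem{Se} R.~Seeley. An estimate near the boundary for the spectral function of the Laplace operator. {\em Amer. J. Math.}, 102:869--902, 1980.

\bibitem{Si} B.~Simon. {\em Trace ideals and their applications}. Second edition, American Mathematical Society, 2005.

\bibitem{So} A.~V. Sobolev. Quasi-classical asymptotics of local Riesz means for the Schr\"odinger operator in a moderate magnetic field. {\em Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 62:325--360, 1995.

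\bibitem{St} E.~M. Stein. {\em Singular integrals and differentiability properties of functions}. Princeton University Press, 1970.

\bibitem{Zw} M.~Zworski. {\em Semiclassical analysis}. American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
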